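\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\TISP}{\mathsf{TISP}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\vol}{\mathrm{vol}}

\title{Deterministic Time-Space Tradeoffs for $k$-SUM\\ Beyond Square-Root Savings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-SUM problem is to decide whether $k$ out of $n$ given numbers add up to zero. Exhaustive search takes $O(n^k)$ time. In linear space, the best worst-case algorithms lower the exponent by $\Theta(\sqrt k)$, with or without randomness.

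We give a deterministic self-reduction from $k$-SUM to small instances in which few sums coincide, and a deterministic collision search that solves such instances quickly. Two consequences follow.
\begin{itemize}
\item For every $\delta>0$ and all sufficiently large $k$, $k$-SUM is in deterministic time $n^{k-\Omega(\delta^{3/7}k^{4/7})}$ and space $O(n^\delta)$. This holds for integers on the word-RAM and for reals on the real-RAM.
\item For some constant $\varepsilon>0$, Subset Sum is in deterministic time $O^*(2^{(1-\varepsilon)n})$ and polynomial space.
\end{itemize}
\end{abstract}

\section{Introduction}

An instance of $k$-SUM consists of $k$ lists of $n$ numbers, and the task is to pick one number from each list so that the total is zero. Trying every choice takes $O(n^k)$ time and almost no memory. Meeting in the middle roughly halves the exponent, but needs $n^{\Omega(k)}$ memory. This paper concerns algorithms with space $O(n^\delta)$, where $\delta$ does not grow with $k$. We say that such an algorithm \emph{saves} $x$ if it runs in $O(n^{k-x})$ time.

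Tradeoffs of this kind go back to Schroeppel and Shamir~\cite{SS}. Lincoln, Vassilevska Williams, Wang and Williams~\cite{LVWW} proved a deterministic self-reduction that turns one instance into $O(kg^{k-1})$ instances of size $n/g$. For large $k$ it saves about $3$ in linear space and about $2$ in space $O(\sqrt n)$. Goldstein, Lewenstein and Porat~\cite{GLP} applied it to sums of blocks of lists, and saved $\delta(\sqrt k-2)$ for $\delta\le1$. As far as we know, theirs is the best deterministic bound in the literature.

Randomness has so far improved this by only a constant factor. Following the dissection technique~\cite{DDKS,AKKM}, Wang~\cite{Wang} saved about $\delta\sqrt{2k}$ on integer inputs. Goldstein et al.\ made his algorithm Las Vegas, and saved about $\sqrt{2\delta k}$ for $\delta>1$. The square root has a common source. To save $m$ in linear space, these algorithms store about $m$ tables, and a typical table is drawn from a block of about $m$ lists.

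Collision search does much better on \emph{random} instances: given access to a random function, it saves $\Omega(k)$~\cite{BGNV}. But it stalls when many tuples have equal sums, as they may in the worst case. So one is led to ask: \emph{can a small-space algorithm save more than $O(\sqrt k)$ on every input?}

\subsection{Our Results}

It can, by a polynomial factor, and neither randomness nor integrality is needed.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that for every $\delta>0$ and every $k\ge k_0(\delta)$, $k$-SUM over the integers or the reals is solvable deterministically in
\[
O\big(n^{\,k-c\,\delta^{3/7}k^{4/7}}\big)\text{ time and }O(n^\delta)\text{ space.}
\]
\end{theorem}

For each fixed $\delta$ and all large $k$, this beats every worst-case bound above, including the randomized ones. The improvement is asymptotic in $k$. Our $c$ is very small and our $k_0$ is very large, and we obtain nothing new for small cases such as $3$-SUM.

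The theorem rests on a new self-reduction, Theorem~\ref{thm:reduction} in Section~\ref{sec:ksum}. Informally, it covers almost all sums of an arbitrary instance by subinstances that fit in memory and in which two random tuples rarely have the same sum. The sums that it misses are few enough for exhaustive search. To save $m$ in linear space we still store about $m$ tables, but each is drawn from only about $m^{3/4}$ lists.

The subinstances are solved by collision search, which we derandomize. Only a small constant fraction of the lists take part in the search, and the other lists merely supply targets. There is therefore time to find, once, a short sequence of hash functions that works for \emph{all} targets. This also has a consequence for Subset Sum, shown in Section~\ref{sec:subsetsum}.

\begin{theorem}\label{thm:subsetsum}
For some absolute constant $\varepsilon>0$, Subset Sum on $n$ integers is solvable deterministically in $O^*(2^{(1-\varepsilon)n})$ time and polynomial space.\footnote{$O^*$ hides factors polynomial in the input length.}
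\end{theorem}

Randomized algorithms achieve $O^*(2^{0.86n})$ time in polynomial space~\cite{BGNV,CJWW}. Our exponent is much closer to $1$, but we know of no earlier deterministic polynomial-space algorithm with an exponent below $1$.

\section{Preliminaries}

\subsection{$k$-SUM, Boxes and Collisions}

\begin{definition}
In the \emph{$k$-SUM problem}, the input is $k$ lists of $n$ numbers each (from $\Z$ or $\R$). We must decide whether some choice of one entry per list has sum zero.
\end{definition}

The version with a single list and $k$ distinct positions reduces to polylogarithmically many such instances: guess a prime of size $O(k^2\log n)$ that separates the $k$ positions, and guess their residues.

We write $A+B=\{a+b:a\in A,\ b\in B\}$, and $\ell A$ for the sumset of $\ell$ copies of $A$. The \emph{collision probability} $\kappa(f)$ of a function $f$ on a finite set is $\Pr[f(x)=f(x')]$, for independent uniform $x,x'$.

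\begin{definition}
A \emph{box} is a product $B=T_1\times\dots\times T_j$ of nonempty finite sets of numbers, called its \emph{sides}. Its \emph{volume} is $\vol(B)=\prod_i|T_i|$, and its \emph{sums} are the elements of $T_1+\dots+T_j$. We write $\kappa(B)$ for the collision probability of the sum function on $B$. The box with no sides has one tuple, whose sum is $0$.
\end{definition}

\subsection{Sampling and Entropy}

We use two standard constructions with short seeds.

\begin{fact}\label{fact:seeds}
Let $Q,q\ge1$. A seed of $O(\log(2Qq))$ bits suffices to specify either of the following, with $O(1)$ arithmetic operations per value.
\begin{enumerate}[(a)]
\item A hash function $[Q]\to[q]$ under which any two distinct elements collide with probability at most $1/q$.
\item A sequence of $q$ samples from $[Q]$ that misses any fixed set of density $\eta$ with probability at most $2/(\eta q)$.
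\end{enumerate}
\end{fact}

Part (a) is from~\cite{CW}. For (b), take a prime $P\ge\max(Q,q)$ and the samples $((\alpha+j\alpha')\bmod P)\bmod Q$ for $0\le j<q$. They are pairwise independent and each hits the set with probability at least $\eta/2$, so Chebyshev's inequality applies.

$H$ and $I$ denote Shannon entropy and mutual information. Beyond their textbook properties, we need the Kaimanovich--Vershik inequality~\cite{KV,Madiman}. For independent, finitely supported $Y,R_1,\dots,R_\ell$ in an abelian group, it gives
\begin{equation}\label{eq:KV}
H(R_1+\dots+R_\ell)\le H(R_1+\dots+R_\ell-Y)\le H(Y)+\sum_{a=1}^\ell\big(H(R_a-Y)-H(Y)\big).
\end{equation}

\subsection{Computational Model}

Our models are those of~\cite{LVWW}. The input is read-only, and only working memory is charged. Integer inputs fit in a machine word of $\Omega(\log n)$ bits. Real inputs sit in registers that support addition and comparison, alongside ordinary words. Subtraction is simulated by storing a real as a difference of two registers. Space counts words and registers, and $\TISP(T,S)$ means deterministic time $O(T)$ and space $O(S)$ at once.

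The parameters $k$ and $\delta$, and the parameter $r$ of Section~\ref{sec:ksum}, are constants. Multiplicative constants may depend on them. \emph{An $O(\cdot)$ in an exponent always hides an absolute constant.} We often work with a set given as an implicit list with repetitions. Its distinct elements can be counted, ranked and enumerated with $O(1)$ counters, in time polynomial in the length of the list.

\subsection{Other Prior Work}

Small-space collision search originates with Pollard~\cite{Pollard}, and we use distinguished points as in van Oorschot and Wiener~\cite{vOW}. Worst-case analyses with a random function are due to Beame, Clifford and Machmouchi~\cite{BCM} and to Bansal, Garg, Nederlof and Vyas~\cite{BGNV}. Chen, Jin, Williams and Wu~\cite{CJWW}, and then Lyu and Zhu~\cite{LZ}, replaced the random function by a hierarchy of hash functions with limited independence. We borrow the idea of such a hierarchy. Fixing its levels one at a time by exhaustive testing follows Nisan's proof that $\mathsf{RL}\subseteq\mathsf{SC}$~\cite{Nisan}.

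Lemma~\ref{lem:growth} below is a relative of the asymmetric Balog--Szemer\'edi--Gowers theorem~\cite[Section~2.6]{TV}; see~\cite{BC} for a version with many summands and~\cite{FJX} for an algorithmic one. The usual proof of that theorem squares a density parameter repeatedly, which is too costly here. Our proof takes from Croot and Sisask~\cite{CS} the device of grouping tuples of samples into translation classes. Conditioning in order to slow the growth of entropy is inspired by~\cite{GGMT,Raghavan}.

Recent work gives truly subquadratic time for $3$-SUM~\cite{AV}, and beats meet-in-the-middle for odd $k$~\cite{CIMY}. Extending an algorithm for a fixed number of lists by exhaustive search saves only a constant, however. The new Subset Sum algorithms of~\cite{OAI} are randomized, and are aimed at the regime of exponential space.

\section{Building Blocks}

We need three tools. The first finds structure in a set that causes many collisions. The second solves instances with few collisions. The third allows the second to run on real numbers.

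\subsection{Slow Growth Lemma}

Let $S$ be a nonempty finite subset of an abelian group, and let $s$ be an integer. Put
\[
S_d=\{z\in S: z+d\in S\},\qquad \Sym=\{d:|S_d|\ge|S|/s\}.
\]
The set $\Sym$ is symmetric and contains $0$. If $|S|\le s^{2t^2}$, then trivially $|\ell\,\Sym|\le s^{O(\ell t^2)}$. We show that on large pieces of $\Sym$, the $t^2$ can be replaced by $t$.

\begin{lemma}[Slow Growth Lemma]\label{lem:growth}
Let $t\ge1$ and $s\ge\max(8,t)$ be integers, and let $|S|\le s^{2t^2}$. There are sets $V(e)\subseteq\Sym$, one for each $e\in\Sym$, with the following properties.
\begin{enumerate}[(a)]
\item If $d$ and $e$ are independent samples from any one distribution on $\Sym$, then $\Pr[d\in V(e)]\ge s^{-5t}$.
\item $|\ell V(e)|\le s^{20\ell t}$ for every $\ell\ge t$.
\item Given a list of $S$, the condition $d\in V(e)$ can be tested in $s^{O(t^3)}$ operations, storing $O(t)$ group elements and counters.
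\end{enumerate}
\end{lemma}

\begin{proof}
Logarithms and entropies are to base $s$. For a vector $o=(o_1,\dots,o_j)$ and a group element $u$, let $o+u=(o_1+u,\dots,o_j+u)$. The \emph{shape} of $o$ is $(o_2-o_1,\dots,o_j-o_1)$. Two vectors have the same shape exactly when they are translates of each other.

\emph{Construction.} Fix $e\in\Sym$. For $o\in S_e^j$, let $\nu(o)\in[1,|S|]$ be the number of $u$ with $o+u\in S_e^j$. Appending a coordinate cannot increase $\nu$, so
\[
\varphi(o)=\lfloor\log\nu(o)\rfloor-\E_{y\in S_e}\lfloor\log\nu(o,y)\rfloor
\]
is nonnegative. The means of $\varphi$ over $S_e^1,\dots,S_e^t$ telescope, and add up to at most $\log|S|\le2t^2$. Let $L=L(e)\le t$ be the first length for which the mean is at most $2t$. Define
\[
G(e)=\{o\in S_e^L:\varphi(o)\le4t\},\qquad
V(e)=\{d\in\Sym:|G(e)\cap S_d^L|\ge s^{-3L}|S|^L\}.
\]
Markov's inequality gives $|G(e)|\ge\frac12|S_e|^L\ge\frac12s^{-L}|S|^L$. Property (c) follows by evaluating these definitions directly.

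\emph{Proof of (a).} For some $L$, the event $L(d)=L(e)=L$ has probability at least $t^{-2}$. Condition on it; $d$ and $e$ remain independent and identically distributed. By Cauchy--Schwarz,
\[
\E\,\frac{|G(d)\cap G(e)|}{|S|^L}=\E_{o\in S^L}\Pr[o\in G(e)]^2\ge\frac{s^{-2L}}4 .
\]
The ratio on the left is at most $1$. So with probability at least $s^{-2L}/8$, it is at least $s^{-2L}/8\ge s^{-3L}$. In that case $d\in V(e)$, because $G(d)\subseteq S_d^L$. The overall probability is at least $t^{-2}s^{-3t}\ge s^{-5t}$.

\emph{Proof of (b).} First let $X$ be any random vector in $G(e)$ whose shape is fixed. Let $R$ be its first coordinate, and let $Y$ be independent and uniform on $S_e$. We claim that
\begin{equation}\label{eq:absorb}
H(R-Y)\le H(Y)+5t .
\end{equation}
Let $\rho$ be the distribution of $R'-Y$, where $R'$ is the first coordinate of an independent uniform vector of that shape in $S_e^L$. For a vector $o\in S_e^L$ of that shape and $y\in S_e$, the outcomes with $R'-Y=o_1-y$ correspond to the translates of $(o,y)$ in $S_e^{L+1}$. Hence $\rho(o_1-y)=\nu(o,y)/(\nu(o)|S_e|)$. Gibbs' inequality now gives
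\[
H(R-Y)\le\E\log\frac1{\rho(R-Y)}=\log|S_e|+\E\log\frac{\nu(X)}{\nu(X,Y)}\le H(Y)+4t+1,
\]
which proves~\eqref{eq:absorb}.

Assume $V(e)\neq\emptyset$. Choose one representation for each element of $\ell V(e)$, and let $\mathbf d=(d_1,\dots,d_\ell)$ be uniform among the chosen representations. Then $\Sigma=d_1+\dots+d_\ell$ has entropy $\log|\ell V(e)|$. Given $\mathbf d$, draw $X_a$ uniformly from $G(e)\cap S_{d_a}^L$, independently for $a=1,\dots,\ell$. Let $Z$ be the list of their shapes, and let $Q$ be the sum of their first coordinates.

Both $(X_a)_a$ and $(X_a+d_a)_a$ take values in $S^{L\ell}$. Given $\mathbf d$, both have entropy at least $L\ell\log|S|-3L\ell$. So each has mutual information at most $3\ell t$ with $\mathbf d$. The first determines $(Z,Q)$ and the second determines $(Z,Q+\Sigma)$. Therefore
\[
I(\mathbf d;Z,Q)\le3\ell t,\qquad I(\mathbf d;Z,Q+\Sigma)\le3\ell t .
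\]
Given $\mathbf d$ and $Z$, the $X_a$ are independent vectors in $G(e)$ with fixed shapes. By~\eqref{eq:KV} and~\eqref{eq:absorb},
\[
H(Q+\Sigma\mid\mathbf d,Z)=H(Q\mid\mathbf d,Z)\le2t^2+5\ell t\le7\ell t .
\]
Finally, since $\Sigma=(Q+\Sigma)-Q$,
\begin{align*}
H(\Sigma)&\le I(\mathbf d;Z)+H(Q\mid Z)+H(Q+\Sigma\mid Z)\\
&\le I(\mathbf d;Z,Q)+I(\mathbf d;Z,Q+\Sigma)+2H(Q\mid\mathbf d,Z)\le20\ell t.\qedhere
\end{align*}
\end{proof}

\subsection{Deterministic Collision Search}

In the next lemma, a \emph{step} is an evaluation of $f$ or $g$, or an arithmetic operation on their values, on $\tau$, or on $O(\log D)$-bit integers. All constants in this subsection are absolute.

\begin{lemma}[Collision Search Lemma]\label{lem:search}
Let $f:[D_1]\to\Z$ and $g:[D_2]\to\Z$ satisfy $\kappa(f),\kappa(g)\le\kappa$. Let $D\ge\max(D_1,D_2,2)$, and suppose that $|f|,|g|\le2^D$. After $D^{O(1)}$ steps of preprocessing, one can answer the following query in $O(D_1D_2\,\kappa^{1/8}\log D)$ steps: given $\tau$, find $x,y$ with $f(x)+g(y)=\tau$, or report that there are none. Both phases are deterministic, and store $O(\log^2D)$ bits and $O(1)$ function values.
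\end{lemma}

We begin with one round of amplification, which makes a function $b$ times as expensive and its useful collisions about $b^2$ times as likely. Fix $b=2^{18}$ and a prime $p\ge100b$, and identify $\F_p$ with $\{0,\dots,p-1\}$. A \emph{marked function} is a map $F:\F_p\to\F_p$ together with a set of \emph{winning} pairs $(u,v)$, all of which satisfy $F(u)=F(v)$. Let $\gamma(F)$ be the fraction of pairs that win.

View $h\in\F_p^{8b}$ as two polynomials $h_0,h_1$ of degree less than $4b$. For uniform $h$, the pairs $(h_0(z),h_1(z))$ are uniform and $4b$-wise independent. Call $z$ \emph{terminal} if $h_1(z)<p/b$. This has probability $\theta\in[1/b,1.01/b]$.

The \emph{chain} from $u$ is the sequence $u_1=u$, $u_{a+1}=h_0(F(u_a))$. It stops when $F(u_a)$ is terminal or $a=b$. Let $F^h(u)$ be the value of $F$ at the end of the chain. We mark $F^h$ as follows. Suppose $F^h(u)=F^h(v)$, and let $(a,a')$ be the lexicographically first pair of positions in the two chains with $F(u_a)=F(v_{a'})$. Then $(u,v)$ wins for $F^h$ if $(u_a,v_{a'})$ wins for $F$.

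\begin{lemma}\label{lem:amplify}
If $\kappa(F)\le b^{-4}$, then for uniform $h$,
\[
\E_h\Big[\gamma(F^h)\cdot\mathbf 1\{\kappa(F^h)\le b^4\kappa(F)\}\Big]\ge2b^{3/2}\gamma(F).
\]
\end{lemma}

\begin{proof}
A \emph{pattern} consists of inputs $u_1,\dots,u_a$, $v_1,\dots,v_{a'}$ and $y_1,\dots,y_j$, with $1\le a,a'\le b/2$ and $0\le j<b/2$. We require that $(u_a,v_{a'})$ wins, and that $F(u_a)=F(v_{a'})$ is the only coincidence among the values of $F$ at these positions. Let $w=a+a'+j-2$. The set $Z$ of these values has size $w+1\le3b/2$.

We say that $h$ \emph{realizes} the pattern if the chains from $u_1$ and $v_1$ are
\[
u_1,\dots,u_a,y_1,\dots,y_j\qquad\text{and}\qquad v_1,\dots,v_{a'},y_1,\dots,y_j .
\]
Equivalently, the last value is terminal, and the other $w$ values are non-terminal and have prescribed images under $h_0$. This has probability $\theta(1-\theta)^wp^{-w}\ge p^{-w}/(5b)$. If $h$ realizes the pattern, then $(u_1,v_1)$ wins for $F^h$, and the pattern can be recovered from $h,u_1,v_1$. So $p^2\gamma(F^h)$ is at least the number of realized patterns.

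To count patterns, fix $a,a',j$ and the winning pair, and choose the other $w$ inputs uniformly. No value of $F$ has probability above $\sqrt{\kappa(F)}$. An unwanted coincidence therefore has probability at most $\binom w2\kappa(F)+w\sqrt{\kappa(F)}\le\frac12$. So the expected number of realized patterns is at least
\[
(b/2)^3\cdot p^2\gamma(F)\cdot\frac12\cdot\frac1{5b}=\frac{b^2}{80}\,p^2\gamma(F).
\]

Now condition on a fixed pattern being realized. This event concerns only the values of $h$ on $Z$, so $h$ is still independent and uniform on any $2b$ further points. A chain that meets a value in $Z$ ends at a value in $Z$. By Cauchy--Schwarz, a uniform input has its value in $Z$ with probability at most $\sqrt{|Z|\kappa(F)}$.

Generate two chains from independent uniform starting points as follows. Prepare two rows of $b$ independent uniform inputs. Each chain reads its inputs from its own row, for as long as the values it meets are new and outside $Z$. If the $2b$ prepared inputs have distinct values and at least one row avoids $Z$, the chains end at different values. Hence the conditional expectation of $\kappa(F^h)$ is at most
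\[
\binom{2b}2\kappa(F)+\Big(b\sqrt{|Z|\kappa(F)}\Big)^2\le2b^3\kappa(F).
\]
By Markov's inequality, $\kappa(F^h)\le b^4\kappa(F)$ with conditional probability at least $\frac12$. Summing over patterns, the expectation in the lemma is at least $b^2\gamma(F)/160\ge2b^{3/2}\gamma(F)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:search}]
If $\kappa>1/4$, use exhaustive search. Otherwise, find a prime $p=\Theta(D^6)$ with $p>\max(256D^6,100b)$ modulo which distinct values of $f$ stay distinct, and likewise for $g$. Only $O(D^3)$ primes fail this test, so one exists. Call $\tau$ \emph{feasible} if its query has a solution. At most $D^2$ targets are feasible, and we can enumerate them.

\emph{The base function.} Decode $u\in\F_p$ into a triple $(i,x,y)\in\{0,1\}\times[D_1]\times[D_2]$ by reducing it modulo $2D_1D_2$. Each triple is obtained with probability within a factor $2$ of uniform. Let $F_0^\tau(u)$ be $f(x)\bmod p$ if $i=0$, and $(\tau-g(y))\bmod p$ if $i=1$. A pair decoding to $(0,x,y')$ and $(1,x',y)$ wins if $f(x)+g(y)=\tau$ over $\Z$, and no other pair wins.

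Collision probability is convex in the distribution of values, so $\kappa(F_0^\tau)\le4\kappa$. For feasible $\tau$, we have $\gamma(F_0^\tau)\ge\eta_0:=1/(16D_1D_2)$.

\emph{The levels.} Let $J$ be the largest integer with $4\kappa b^{4J}\le1$. Then $b^J=\Theta(\kappa^{-1/4})$, and $J=O(\log D)$ because $\kappa\ge1/D$. We will choose $\alpha_j,\alpha_j'\in\F_p^{8b}$ for $j=1,\dots,J$. For $\omega\in\F_p$, they define
\[
F_0^{\tau,\omega}=F_0^\tau,\qquad F_j^{\tau,\omega}=\big(F_{j-1}^{\tau,\omega}\big)^{\alpha_j+\omega\alpha_j'} .
\]
The \emph{score} of $F_j^{\tau,\omega}$ is $\gamma(F_j^{\tau,\omega})$ if its collision probability is at most $4\kappa b^{4j}$, and $0$ otherwise. We maintain the following invariant: for every feasible $\tau$, the average score over $\omega$ is at least $\eta_j:=b^{3j/2}\eta_0$.

Suppose that it holds at level $j-1<J$, and choose $\alpha_j,\alpha_j'$ uniformly. Fix a feasible $\tau$. By Lemma~\ref{lem:amplify}, the new average score has expectation at least $2\eta_j$. It is an average of $p$ pairwise independent variables in $[0,1]$. So it falls below $\eta_j$ with probability at most $1/(p\eta_j^2)\le256D^4/p<D^{-2}$. Hence some choice works for all feasible $\tau$.

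We find such a choice by trying all $p^{16b}=D^{O(1)}$ candidates and computing the scores exactly. One evaluation of $F_j^{\tau,\omega}$ takes $O(b^j)=O(D)$ steps, so the search takes $D^{O(1)}$ steps.

\emph{The queries.} To test whether a pair wins at level $j$, we compute its two chains and recurse on at most one pair at level $j-1$. This takes $O(b^j)$ steps in all, and a winning pair yields a solution.

For feasible $\tau$, at least an $\eta_J$ fraction of the triples $(\omega,u,v)$ have $(u,v)$ winning for $F_J^{\tau,\omega}$. By Fact~\ref{fact:seeds}(b), a sequence of $\lceil4/\eta_J\rceil$ samples contains such a triple with probability at least $\frac12$. During preprocessing we repeatedly store a seed that succeeds for at least half of the feasible targets not yet served. After $O(\log D)$ seeds, all are served. A query tests every triple generated by the stored seeds, which takes
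\[
O(b^J\eta_J^{-1}\log D)=O(D_1D_2\,b^{-J/2}\log D)=O(D_1D_2\,\kappa^{1/8}\log D)
\]
steps. Each seed and each level of recursion occupies $O(\log D)$ bits.
\end{proof}

\subsection{From Reals to Integers}

Collision search hashes its values, so it needs integers. We obtain them by the method of Frank and Tardos~\cite{FT}, which Fischer, Polak and Schmidt~\cite{FPS} recently applied to real $3$-SUM. We use the following form of simultaneous Diophantine approximation~\cite[Section~3.1]{FPS}. Let $a\in\R^d$ with $\lambda=\|a\|_\infty>0$, and let $Q\ge1$ be an integer. In $(d\log 2Q)^{O(1)}$ time, using only additions and comparisons on reals, one can find integers $q,p_1,\dots,p_d$ with
\begin{equation}\label{eq:dirichlet}
1\le q\le2^{d^2+d}Q^d\qquad\text{and}\qquad|qa_i-\lambda p_i|<\lambda/Q\quad\text{for all }i.
\end{equation}
We must also encode targets that arrive later, so we give the argument in full.

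\begin{lemma}\label{lem:encode}
Let $K$ be a constant, and let $a_1,\dots,a_d$ be numbers. Call a sum of at most $K$ of them a \emph{short sum}. There is a map $\psi:\R\to\Z$ that is injective on short sums and sends each short sum $\sum_j a_{i_j}$ to $\sum_j\psi(a_{i_j})$. Its values have $O(d^{O(1)})$ bits, and are computable in $O(d^{O(1)})$ time and space.
\end{lemma}

\begin{proof}
To compute $\psi(\tau)$, repeat the following while $a\ne0$. Find $q,p$ as in~\eqref{eq:dirichlet} with $Q=2K$, and note that $|p_i|\le q$. By binary search, find an integer $\pi\in[-Kq,Kq]$ nearest to $q\tau/\lambda$, and record it as a digit. Replace $a$ by $qa-\lambda p$, and $\tau$ by $q\tau-\lambda\pi$.

Zero entries of $a$ stay zero, and entries equal to $\pm\lambda$ become zero. So there are at most $d$ rounds. The numbers $q,p,\lambda$ do not depend on $\tau$.

If $\tau=\sum_ja_{i_j}$ is a short sum, then $|q\tau-\lambda\sum_jp_{i_j}|<\lambda/2$. Hence $\pi=\sum_jp_{i_j}$, and the new $\tau$ is the same short sum of the new entries. Thus digits add, and the last $\tau$ is $0$. Undoing the rounds recovers a short sum from its digits.

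Let $\psi(\tau)$ be the integer with these signed digits, in a base larger than $2Kq$ for every round. On the word-RAM, every intermediate number is an integer combination of the inputs with $O(d^{O(1)})$-bit coefficients, so the same bounds hold there.
\end{proof}

\section{Subset Sum in Polynomial Space}\label{sec:subsetsum}

Subset Sum is the easier of our two applications, because there many distinct sums already force a small collision probability. This observation is due to Austrin, Kaski, Koivisto and Nederlof~\cite{AKKN}, and our case distinction follows~\cite{BGNV}.

\begin{proof}[Proof of Theorem~\ref{thm:subsetsum}]
Set aside two disjoint groups of $q=\lfloor\varepsilon_0n\rfloor$ items, for a small constant $\varepsilon_0>0$. Count the distinct subset sums of each group, in $O^*(4^q)$ time.

Suppose that one group has at most $2^{0.9q}$ distinct sums. Enumerate them, and for each one try all subsets of the other $n-q$ items. This takes $O^*(4^q+2^{n-0.1q})$ time.

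Otherwise, consider either group. Let $X\subseteq\{0,1\}^q$ be a family of subsets that all have the same sum, and let $Y\subseteq\{0,1\}^q$ contain one subset for each distinct sum. The map $(x,y)\mapsto x+y\in\{0,1,2\}^q$ is injective on $X\times Y$, because the weighted sum of $x+y$ determines $y$. Hence $|X|\le3^q/2^{0.9q}\le2^{0.7q}$. So the subset-sum function of each group has collision probability at most $2^{-0.3q}$.

Apply Lemma~\ref{lem:search} to these two functions, with $D$ equal to $2^q$ plus the input length. Make one query for each subset of the remaining $n-2q$ items. The space is polynomial, and the time is $O^*(2^{O(q)}+2^{n-2q}\cdot2^{2q-0.3q/8})$. For small enough $\varepsilon_0$, both cases take $O^*(2^{n-q/30})$ time.
\end{proof}

\section{$k$-SUM}\label{sec:ksum}

That case distinction fails for $k$-SUM. If half of each list is generic and the other half lies in a short interval, then there are $\Omega(n^k)$ distinct sums, and yet the collision probability is $\Omega(1/n)$. The lists must first be taken apart.

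\subsection{$k$-SUM Self-Reduction}

Throughout this subsection, $r$ is a positive multiple of $6$, the integer $s$ is large in terms of $r$, and
\[
t=r^2,\qquad m=r^4,\qquad \ell=m/6,\qquad N\ge s^{720r^3}.
\]
We assume that an index in $[N]$ fits in $O(1)$ words.

\begin{theorem}[Self-Reduction Theorem]\label{thm:reduction}
Let $A_1,\dots,A_m$ be sets of numbers, each given as a read-only list of length $N$, possibly with repetitions. In deterministic $O(N^{O(m)})$ time and $O(s)$ space, one can output a sequence of boxes $B\subseteq A_1\times\dots\times A_m$ such that:
\begin{enumerate}[(a)]
\item every box has sides of size at most $s$, and satisfies $\kappa(B)\le s^{-m/30}$;
\item the total volume of the boxes is $O(N^m)$;
\item all but $O(N^ms^{-m/60})$ elements of $A_1+\dots+A_m$ are sums of some box.
\end{enumerate}
\end{theorem}

We try to build a box one side at a time, lowering its collision probability with each new side. The next lemma says that nearly every element either helps us do so, or lies in one of a few sets of slow growth.

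\begin{lemma}[Partition Lemma]\label{lem:partition}
Let $B$ be a stored box with at most $m$ sides of size at most $s$. Let $A$ be a set given as a list of length $N$. Then $A$ can be partitioned into
\begin{itemize}
\item \emph{tables} $T$, each with $|T|=s$ and $\kappa(B\times T)\le s^{-1/4}\kappa(B)$;
\item at most $N^{1/9}$ \emph{classes} $P$, each with $|\ell P|\le s^{20\ell t}$;
\item one \emph{remainder}, of size at most $7Ns^{-1/3}$.
\end{itemize}
The part containing a given element can be identified in $O(N^{O(m)})$ time and $O(1)$ extra space.
\end{lemma}

\begin{proof}
Let $\mu(z)$ be the number of tuples of $B$ with sum $z$, and put
\[
S=\{(z,j)\in\R\times\Z:1\le j\le\mu(z)^2\}.
\]
Then $|S|=\sum_z\mu(z)^2=\kappa(B)\vol(B)^2\le s^{2t^2}$, so Lemma~\ref{lem:growth} applies to $S$. We identify a number $d$ with $(d,0)$, so that $|S_d|=\sum_z\min(\mu(z),\mu(z+d))^2$.

The correlation $\sum_z\mu(z)\mu(z+d)$ is always at most $|S|$. Writing each product as a minimum times a maximum, Cauchy--Schwarz also gives
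\begin{equation}\label{eq:corr}
\sum_z\mu(z)\mu(z+d)\le\sqrt{|S_d|\cdot2|S|}\le|S|\sqrt{2/s}\qquad\text{for }d\notin\Sym .
\end{equation}
Call $x,x'\in A$ \emph{adjacent} if $x-x'\in\Sym$; in particular, $x$ is adjacent to itself. Call $x$ \emph{light} if it is adjacent to at most $N/s$ elements, and \emph{heavy} otherwise.

\emph{Light elements form tables.} Hash the light elements, by their ranks, into $q=\lceil Ns^{-4/3}\rceil$ buckets. By Fact~\ref{fact:seeds}(a), for some seed at most $N+N^2/(sq)\le2Ns^{1/3}$ ordered adjacent pairs share a bucket. Take the first such seed.

Cut each bucket into groups of exactly $s$ elements. At most $qs\le2Ns^{-1/3}$ elements are left over, and we put them in the remainder. We do the same with every group that contains more than $s^{5/3}$ ordered adjacent pairs. These groups hold at most $2Ns^{-1/3}$ elements in all. Every other group $T$ is a table, because by~\eqref{eq:corr},
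\[
\frac{\kappa(B\times T)}{\kappa(B)}=\frac1{s^2|S|}\sum_{x,x'\in T}\sum_z\mu(z)\mu(z+x-x')\le s^{-1/3}+\sqrt{2/s}\le s^{-1/4}.
\]

\emph{Heavy elements form classes.} Say that a triple $(x_0,x_1,x_2)\in A^3$ \emph{catches} $x$ if $x_1-x_2\in\Sym$ and $x-x_0\in V(x_1-x_2)$. Let $U$ be the set of heavy elements caught by less than an $s^{-9t}$ fraction of the triples. We claim that $|U|\le N/s$.

If not, there are more than $N^2/s^2$ adjacent pairs in $U\times A$. Apply Lemma~\ref{lem:growth}(a) to the difference of a uniform such pair. It gives at least $N^4s^{-4-5t}\ge|A|^4s^{-9t}$ quadruples in which $(x_0,x_1,x_2)$ catches an element $x\in U$. So some $x\in U$ is caught by at least $|A|^3s^{-9t}$ triples, a contradiction.

Now sample $s^{10t}\le N^{1/9}$ triples using Fact~\ref{fact:seeds}(b). A heavy element outside $U$ escapes all of them with probability at most $2/s$. Take the first seed for which at most $3N/s$ heavy elements escape, and put those elements in the remainder. Group the other heavy elements by the first triple that catches them. Each group lies in a translate of some $V(e)$, so it is a class by Lemma~\ref{lem:growth}(b).

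\emph{Resources.} Every quantity above is computed by exhaustive loops, nested to an absolute constant depth. Each loop ranges over seeds, list entries, tuples of $B$, or vectors of at most $t+1$ elements of $S$. Each therefore has length at most $N^{O(1)}s^{O(t^3)}\le N^{O(m)}$.
\end{proof}

It remains to handle tuples that fall mostly in classes. We will arrange those classes in windows of $r$, so that within a window each class has little overlap with the sum of its predecessors. If this cannot be done, many classes lie close to the sum of fewer than $r$ classes, and slow growth shows that they have few distinct sums.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We traverse a tree of depth $m$. A node at depth $i-1$ is a sequence of parts $P_1\subseteq A_1,\dots,P_{i-1}\subseteq A_{i-1}$. Its children are given by the nonempty parts of $A_i$ from Lemma~\ref{lem:partition}, where $B$ is the product of those $P_j$ that are tables. The products $P_1\times\dots\times P_m$ at the leaves partition $A_1\times\dots\times A_m$.

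Fix $I\subseteq[m]$. Summing over the tree from the bottom level upward gives
\begin{align}
\sum_{\substack{\text{leaves where }P_i\text{ is a}\\ \text{remainder for all }i\in I}}\ \prod_{i=1}^m|P_i|&\le N^m(7s^{-1/3})^{|I|},\label{eq:rem}\\
\sum_{\substack{\text{leaves where }P_i\text{ is a}\\ \text{class for all }i\in I}}\ \prod_{i\notin I}|P_i|&\le N^{m-|I|}N^{|I|/9}.\label{eq:cls}
\end{align}
Every leaf has at least $m/3$ parts of one kind. We treat it by the first case that applies.

\medskip\noindent\textbf{Case 1: at least $m/3$ tables.} The product of the tables has collision probability at most $s^{-m/12}$. Split every other part into singletons, which does not affect this probability, and output all the resulting boxes.

\medskip\noindent\textbf{Case 2: at least $m/3$ remainders.} Output nothing. By~\eqref{eq:rem}, these leaves contain $O(N^ms^{-m/9})$ tuples in total.

\medskip\noindent\textbf{Case 3: at least $m/3=2\ell$ classes.} Let $C$ be the set of indices of the classes. For $W\subseteq C$ with $|W|<r$, and for $i\in C\setminus W$, put
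\[
\Delta_W=\sum_{j\in W}(P_j-P_j),\qquad
U(W,i)=\{x\in P_i:|P_i\cap(x+\Delta_W)|\le N^{1/3}\},
\]
where $\Delta_\emptyset=\{0\}$. If $U(W,i)$ has fewer than $N^{2/3}$ elements, redefine it to be empty.

A \emph{schedule} is a sequence of $\ell$ distinct indices from $C$, cut into consecutive \emph{windows} of length $r$. For an index $i$ in a schedule, let $U_i=U(W,i)$, where $W$ consists of the predecessors of $i$ in its window. A tuple $(x_1,\dots,x_m)$ of the leaf \emph{obeys} the schedule if $x_i\in U_i$ for every scheduled $i$. There are $O(1)$ schedules.

\smallskip\emph{Step 1: the tuples that obey no schedule have few sums.}
Given such a tuple, try to build a schedule greedily. At each point, append an unused $i\in C$ with $x_i\in U(W,i)$, where $W$ is the current incomplete window. The process gets stuck before reaching length $\ell$. So there are a set $W$ with $|W|<r$ and a set $I\subseteq C\setminus W$ with $|I|=\ell$ such that $x_i\notin U(W,i)$ for all $i\in I$.

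We claim that $P_i\setminus U(W,i)$ is covered by $2N^{2/3}$ translates of $2\Delta_W$. Among the sets $P_i\cap(x+\Delta_W)$, $x\in P_i$, that have more than $N^{1/3}$ elements, take a maximal disjoint family. It has at most $N^{2/3}$ members. Every $x$ that defines a set of this size lies in $x^*+2\Delta_W$, for the center $x^*$ of some member. The other points of $P_i\setminus U(W,i)$ were removed by the redefinition. There are fewer than $N^{2/3}$ of them, and each gets its own translate.

Since the $P_j$ are classes,
\[
|2\ell\Delta_W|\le\prod_{j\in W}|\ell P_j|^4\le s^{80\ell tr}=s^{80\ell r^3}\le N^{\ell/9}.
\]
So the tuples of this leaf that get stuck with a given $W$ and $I$ have at most
\[
(2N^{2/3})^\ell\,N^{\ell/9}\prod_{i\notin I}|P_i|=2^\ell N^{7\ell/9}\prod_{i\notin I}|P_i|
\]
distinct sums. Sum this over all leaves using~\eqref{eq:cls}, and over the $O(1)$ choices of $W$ and $I$. The total is $O(N^{m-\ell/9})$, which is $O(N^ms^{-m/60})$.

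\smallskip\emph{Step 2: within a schedule, no sum is popular.}
Fix a schedule whose sets $U_i$ are all nonempty. Let $I$ consist of more than $\ell/2$ scheduled indices. We claim that any given sum is attained by at most an $s^{-\ell}$ fraction of $\prod_{i\in I}U_i$.

Some window meets $I$ in a set $I_0$ of more than $r/2$ indices. Fix the coordinates in $I\setminus I_0$. Let $i$ be the last index of $I_0$ in the window, and let $W$ be the set of its predecessors there. If two tuples attain the given sum, their $i$th coordinates differ by an element of $\Delta_W$. By the definition of $U_i$, this leaves at most $N^{1/3}\le N^{-1/3}|U_i|$ possibilities for that coordinate.

Fix one of them, and repeat with the previous index of $I_0$. The fraction is thus at most $N^{-|I_0|/3}\le N^{-r/6}\le s^{-\ell}$.

\smallskip\emph{Step 3: cutting a schedule into boxes.}
Let $v=\prod_i|U_i|$, taken over the scheduled indices. Hash each $U_i$ into $\lceil|U_i|/s\rceil$ buckets using Fact~\ref{fact:seeds}(a), with independent seeds. A \emph{clash} is an ordered pair of tuples in $\prod_iU_i$ that have the same sum and share a bucket in every coordinate.

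Consider the clashes whose two tuples differ exactly on a set $I$, possibly empty. Their expected number is at most $vs^{|I|}$. If $|I|>\ell/2$, Step~2 improves this to $vs^{|I|-\ell}\le v$. So some choice of seeds gives at most $2^\ell vs^{\ell/2}$ clashes. We find one by trying all $N^{O(\ell)}$ choices.

Cut every bucket into as few pieces of size at most $s$ as possible. Each $U_i$ yields at most $3|U_i|/s$ pieces, so $\prod_iU_i$ is partitioned into at most $3^\ell vs^{-\ell}$ boxes. We discard two kinds of boxes.
\begin{itemize}
\item Those of volume less than $s^{0.9\ell}$. Their total volume is $O(vs^{-0.1\ell})$.
\item Those containing more than $s^{1.6\ell}$ clashes. There are $O(vs^{-1.1\ell})$ of them, so their total volume is also $O(vs^{-0.1\ell})$.
\end{itemize}
Every other box has collision probability at most $s^{1.6\ell-1.8\ell}=s^{-m/30}$. We extend it in all possible ways by singletons from the unscheduled parts, and output the results. The obeying tuples that are lost form an $O(s^{-m/60})$ fraction of the leaf. We do this for every schedule whose sets $U_i$ are all nonempty.

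\medskip
All output boxes satisfy (a). The boxes from one leaf have total volume at most a constant times the size of the leaf, which gives (b). Adding the losses in Case~2, Step~1 and Step~3 gives (c).

We store only the tables on the current path, the names of the other parts on it, the current box, and $O(1)$ seeds and counters. Membership in a part is recomputed when needed by Lemma~\ref{lem:partition}. That computation refers only to the input and to stored tables, so its cost does not multiply across the levels of the tree. There are at most $N^m$ leaves, and each is handled by loops of length $O(N^{O(m)})$, nested to an absolute constant depth. The time and space bounds follow.
\end{proof}

\subsection{Applying the Self-Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C_0$ and $C_1$ be large absolute constants. Put $\sigma=\delta/C_0$, and let $r$ be the largest multiple of $6$ with $C_1\sigma r^7\le k$. For $k\ge k_0(\delta)$, we may assume that $r$ exceeds any given absolute constant and that $\sigma r^3\ge1$. Set
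\[
m=r^4,\qquad s=\lfloor n^\sigma\rfloor,\qquad\beta=\lceil720\sigma r^3\rceil,\qquad N=n^\beta .
\]
Then $N\ge s^{720r^3}$ and $m\beta\le721k/C_1$. For large enough $C_1$, every cost of the form $N^{O(m)}$ below is therefore at most $n^{k/2}$.

Form $m$ \emph{left} blocks and $m$ \emph{right} blocks, of $\beta$ lists each. Call the other $k-2m\beta$ lists \emph{outer}. The sums within one block form an implicit list of length $N$. So Theorem~\ref{thm:reduction} gives a sequence of left boxes and a sequence of right boxes, which we regenerate whenever they are needed. The algorithm has two phases.

\begin{enumerate}
\item Enumerate the distinct sums of the $m\beta$ left lists. For each one that is not a sum of any left box, try all choices from the other $k-m\beta$ lists. Then do the same on the right.
\item For each left box $B$ and right box $B'$, let $\psi$ be the map of Lemma~\ref{lem:encode} for the at most $2ms$ numbers in their sides, with $K=2m$. Let $f$ and $g$ send a tuple of $B$ and of $B'$, respectively, to $\psi$ of its sum. Preprocess $f$ and $g$ by Lemma~\ref{lem:search}. For each tuple of the outer lists, with sum $z$, query $\psi(-z)$. If the query returns a pair, check it against the original numbers.
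\end{enumerate}

\emph{Correctness.} We accept only after checking a solution. Conversely, suppose that a solution exists. If its left sum or its right sum is not a sum of any box, Phase~1 finds a solution. Otherwise, for some $B$, $B'$ and $z$, the number $-z$ is a sum of $B$ plus a sum of $B'$. Since $\psi$ is additive on short sums, the query $\psi(-z)$ returns a pair. Since $\psi$ is injective on short sums, that pair has sum $-z$.

\emph{Time.} Listing the boxes, finding the missed sums and all preprocessing take $O(N^{O(m)})$ time in total, which is $O(n^{k/2})$. By Theorem~\ref{thm:reduction}(c), the searches in Phase~1 take $O(n^ks^{-m/60})$ time.

In Phase~2, injectivity of $\psi$ gives $\kappa(f),\kappa(g)\le s^{-m/30}$. We may take $D=s^m$ in Lemma~\ref{lem:search}, and a step costs $O(s^{O(1)})$ time. By Theorem~\ref{thm:reduction}(b), all queries together take time
\[
O\Big(n^{k-2m\beta}\sum_{B,B'}\vol(B)\vol(B')\,s^{-m/240+O(1)}\Big)=O\big(n^ks^{-m/240+O(1)}\big).
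\]
As $m$ is large, this is $O(n^{k-\sigma m/300})$, which also bounds the two earlier terms. By the choice of $r$,
\[
\sigma m=\sigma r^4=\Theta\big(\sigma\,(k/\sigma)^{4/7}\big)=\Theta\big(\delta^{3/7}k^{4/7}\big),
\]
with absolute implied constants.

\emph{Space.} The box generators use $O(s)$ space, the map $\psi$ uses $O(s^{O(1)})$, and collision search adds $O(\log^2n)$ bits. For large enough $C_0$, the total is $O(s^{C_0})=O(n^\delta)$.
\end{proof}

\section{Future Work}

Can $k$-SUM be solved in linear space and $O(n^{(1-\varepsilon)k})$ time, for a fixed $\varepsilon>0$ and all large $k$? By Lemma~\ref{lem:search}, it would be enough to prove Theorem~\ref{thm:reduction} with $N=s^{O(1)}$.

Our proof needs $N=s^{\Theta(m^{3/4})}$ for the following reason. The Slow Growth Lemma loses a factor $s^{O(\sqrt m)}$ per summand. A window must contain about $m/\log_sN$ classes, and the product of their losses must stay below $N$. A stronger growth bound, or an argument that avoids multiplying the losses, would improve the exponent $4/7$.

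It also remains open whether any small value of $k$ can benefit from these methods, and how close a deterministic polynomial-space algorithm for Subset Sum can come to $O^*(2^{0.86n})$ time.

\end{document}
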